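\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\kbar}{\bar{k}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Supp}{Supp}

\allowdisplaybreaks
\begin{document}

\title[A counting form of the generalized subspace theorem]{A counting form of the generalized Schmidt subspace theorem for closed subschemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The subspace theorem of Heier and Levin bounds a sum of local heights, weighted by Seshadri constants, by $(n+1+\epsilon)h_A$ outside a proper closed subset of an $n$-dimensional projective variety. Under the same hypotheses, we strengthen this inequality to the convergence of a series over rational points. It follows that, outside a proper closed subset, the sum exceeds $c\,h_A$ at only $O(B^{(n+1+\epsilon-c)/\sigma})$ points of height at most $B$, for every $c\leq n+1$. Here $\sigma\geq 1$ is the least normalized degree of a subvariety through a general point. The exponent is sharp on projective space for all $0\leq c<n+1$. We prove corresponding results for weighted subschemes in arbitrary position and for the inequality of Ru and Vojta. The proof combines the parametric subspace theorem with an iterated determinant method and the Brunn--Minkowski inequality.
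\end{abstract}

\maketitle

\section{Introduction}

Schmidt's subspace theorem was carried from hyperplanes to divisors on projective varieties by Corvaja and Zannier \cite{CZ} and by Evertse and Ferretti \cite{EF08}. Heier and Levin \cite[Theorem 1.3]{HL} then allowed closed subschemes of any dimension, weighting each by its Seshadri constant.

\begin{theorem}[Heier--Levin]\label{HLthm}
Let $A$ be an ample Cartier divisor on an $n$-dimensional projective variety $X$ over a number field $k$, and let $S$ be a finite set of places of $k$. Suppose given, for every $v\in S$, closed subschemes $Y_{0,v},\ldots,Y_{n,v}$ of $X$ in general position, and put
\[
\Psi(P)=\sum_{v\in S}\sum_{i=0}^n\epsilon_{Y_{i,v}}(A)\lambda_{Y_{i,v},v}(P).
\]
For every $\epsilon>0$, the inequality $\Psi(P)<(n+1+\epsilon)h_A(P)$ holds for all $P\in X(k)$ outside a proper Zariski-closed subset of $X$.
\end{theorem}

Here $\lambda_{Y,v}$ is a local height and $\epsilon_Y(A)$ is the Seshadri constant. We normalize heights relative to $k$ and write $H_A=\exp h_A$. Thus $\mathbb{P}^n(k)$ has on the order of $B^{n+1}$ points with $H\leq B$.

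Theorem \ref{HLthm} gives no information about the points with $\Psi\geq c\,h_A$ when $c\leq n+1$. For hyperplanes in $\mathbb{P}^n$, a volume computation suggests that at most about $B^{n+1-c}$ such points have height at most $B$, and the subspace theorem covers the range in which this exponent is negative. We show that the bound holds in the whole range, and in the full generality of Theorem \ref{HLthm}. It improves when a general point of $X$ lies on no subvariety of small degree. To express this, let
\begin{equation}\label{sigmadef}
\sigma(A)=\sup_U\,\inf_V\,(A^{\dim V}\cdot V)^{1/\dim V},
\end{equation}
where $U$ runs over the nonempty open subsets of $X_{\kbar}$, and $V$ over the subvarieties of $X_{\kbar}$ of positive dimension that meet $U$. Degrees are positive integers, so $\sigma(A)\geq 1$. The following is our main theorem.

\begin{theorem}\label{mthm}
Under the hypotheses of Theorem \ref{HLthm}, for every $\epsilon>0$ there is a proper Zariski-closed subset $Z\subset X$ such that
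\begin{equation}\label{series}
\sum_{P\in X(k)\setminus Z}\left(\frac{\exp\Psi(P)}{H_A(P)^{n+1+\epsilon}}\right)^{1/\sigma(A)}<\infty.
\end{equation}
\end{theorem}

Theorem \ref{HLthm} amounts to saying that all but finitely many terms of this series are less than $1$. Convergence also bounds the number of terms of any given size, and we obtain at once:

\begin{corollary}\label{count}
With $Z$ as in Theorem \ref{mthm}, we have, uniformly for $0\leq c\leq n+1+\epsilon$ and $B\geq 1$,
\[
\#\{P\in X(k)\setminus Z\mid H_A(P)\leq B,\ \Psi(P)\geq c\,h_A(P)\}\ll B^{(n+1+\epsilon-c)/\sigma(A)}.
\]
\end{corollary}

Apart from $\epsilon$, the exponent is attained on $\mathbb{P}^n$ for every $c\in[0,n+1)$; see Example \ref{exPn}. One might hope to replace $(n+1)/\sigma(A)$ by the true growth exponent $\alpha$ of the rational points, that is, to use the power $\alpha/(n+1)$ in \eqref{series}. Example \ref{excone} shows that this is false.

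Heier and Levin \cite[Theorem 1.2]{HL2} later extended their inequality to weighted subschemes in arbitrary position. We prove Theorem \ref{mthm} in that generality, with an exceptional set that does not depend on the field, the places, or the weights.

\begin{theorem}\label{wthm}
Let $X$, $A$, and $k$ be as above, let $Y_1,\ldots,Y_q$ be proper closed subschemes of $X$, and let $\epsilon>0$. There is a proper Zariski-closed subset $Z\subset X$ with the following property. Let $K$ be a finite extension of $k$ and $S$ a finite set of places of $K$. Let $c_{i,v}\geq 0$ be real numbers such that
\begin{equation}\label{weights}
\sum_{i:\ W\subset\Supp Y_i}c_{i,v}\leq\codim W
\end{equation}
for all $v\in S$ and all nonempty closed subsets $W\subset X$. Then \eqref{series} holds over $K$ for
\[
\Psi(P)=\sum_{v\in S}\sum_{i=1}^qc_{i,v}\,\epsilon_{Y_i}(A)\lambda_{Y_i,v}(P).
\]
\end{theorem}

Write $m_{Y,S}=\sum_{v\in S}\lambda_{Y,v}$. Theorem \ref{wthm} applies to $\Psi=\sum_i\epsilon_{Y_i}(A)m_{Y_i,S}$ for any number of subschemes in general position. It also applies to $\Psi=(\codim Y)\epsilon_Y(A)m_{Y,S}$ for a single subscheme $Y$. When $Y$ is a point, this gives a counting form of a theorem of McKinnon and Roth \cite[Theorem 6.2]{MR}. When all the weights vanish, it gives a bound for the number of rational points.

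\begin{corollary}\label{manin}
Let $U\subset X$ be open and $s>0$. Suppose that $A^{\dim V}\cdot V\geq s^{\dim V}$ for every subvariety $V$ of $X_{\kbar}$ of positive dimension that meets $U$. Then, for every $\epsilon>0$,
\[
\#\{P\in U(k)\mid H_A(P)\leq B\}\ll B^{(n+1)/s+\epsilon}.
\]
In particular, for every ample Cartier divisor $A$, there are $O(B^{n+1+\epsilon})$ points of $X(k)$ with $H_A\leq B$.
\end{corollary}

The method applies equally to the inequality of Ru and Vojta \cite{RV}. Recall that effective Cartier divisors \emph{intersect properly} if, at every point, local equations of those passing through the point form a regular sequence.

\begin{theorem}\label{betathm}
Let $X$, $A$, $k$, and $S$ be as in Theorem \ref{HLthm}. Let $D_1,\ldots,D_q$ be nonzero effective Cartier divisors on $X$ that intersect properly, and put
\[
\beta_{A,D_i}=\liminf_{l\to\infty}\frac{\sum_{j\geq1}h^0(X,lA-jD_i)}{l\,h^0(X,lA)}.
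\]
Then the conclusion of Theorem \ref{mthm} holds for $\Psi=(n+1)\sum_i\beta_{A,D_i}m_{D_i,S}$.
\end{theorem}

The extensions of Theorem \ref{HLthm} known to us weaken the position hypothesis \cite{HR,HL2,NC} or use beta constants in place of Seshadri constants \cite{RW,Vojta,HLX}. Their conclusions are inequalities at individual points. For hyperplanes in $\mathbb{P}^n$, Corollary \ref{count} follows from the parametric subspace theorem and the geometry of numbers, and related counts for decomposable forms were given by Thunder \cite{Thunder} and by Bugeaud, Evertse, and Gy\H{o}ry \cite{BEG}. Under a hypothesis like that of Corollary \ref{manin}, Brunebarbe and Maculan \cite{BM}, following Ellenberg, Lawrence, and Venkatesh \cite{ELV}, obtained an exponent whose numerator is quadratic in $n$. For surfaces of degree $d$, the exponent $3/\sqrt d$ occurs in work of Salberger \cite{Sal}. Our bounds are ineffective, and our exceptional sets depend on $\epsilon$. For a particular variety, the conjectures of Batyrev--Manin and Vojta often predict more than we prove.

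The proof uses the determinant method of Bombieri and Pila \cite{BP}, in the $p$-adic form developed by Heath-Brown \cite{HB} and Salberger \cite{Sal}. That method usually covers the points by auxiliary hypersurfaces and then counts on each of them, with a loss at each drop in dimension. We instead keep a single nonzero determinant, and fill it with clusters of congruent points drawn from many subvarieties. The Brunn--Minkowski inequality bounds the divisibility contributed by a cluster from below by a quantity that is additive over the clusters, so that almost nothing is lost when the dimension drops. The parametric subspace theorem of Faltings and W\"ustholz \cite{FW} and Evertse and Ferretti \cite{EF13} allows different clusters to have unrelated heights. This is what produces an exceptional set independent of $B$.

Section \ref{background} collects definitions and known results. Section \ref{bases} proves a counting theorem for bases of a linear system, from which Section \ref{proofs} deduces the statements above. Section \ref{examples} contains the two examples.

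\section{Background material}\label{background}

Varieties are geometrically integral; this costs nothing, since a variety over $k$ with dense $k$-points is geometrically integral. We assume that $n\geq1$ and that the closed subschemes being approximated are nonempty. The phrase ``for sufficiently divisible $M$'' means for all positive multiples of some positive integer.

For a place $v$ of a number field $K$ above a place $p$ of $\mathbb{Q}$, put $\|x\|_v=|N_{K_v/\mathbb{Q}_p}(x)|_p$. Heights of $K$-points are formed with these absolute values. We use Silverman's local heights \cite{Sil}, chosen to be nonnegative. They are defined up to $O(1)$, which does not affect the convergence of \eqref{series}. Up to $O(1)$, they are additive and monotone in the subscheme, and $\lambda_{Y\cap Y',v}=\min\{\lambda_{Y,v},\lambda_{Y',v}\}$. For a nonzero section $s$ of a line bundle, $\lambda_{s,v}$ denotes the local height of its divisor.

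\begin{definition}
Let $\pi:\tilde X\to X$ be the blowing-up along $Y$, and write $\II_Y\cdot\OO_{\tilde X}=\OO_{\tilde X}(-E)$. The \emph{Seshadri constant} $\epsilon_Y(A)$ is the supremum of the rational $\gamma\geq0$ for which $\pi^*A-\gamma E$ is nef. Closed subschemes are in \emph{general position} if any $j\leq n+1$ of them meet in codimension at least $j$. The empty set has codimension $n+1$.
\end{definition}

The next lemma is contained in \cite[Section 3]{HL}.

\begin{lemma}\label{sections}
Let $\gamma$ be rational with $0<\gamma<\epsilon_Y(A)$. For sufficiently divisible $M$, the common zero set of $H^0(X,\OO(MA)\otimes\II_Y^{\gamma M})$ is $\Supp Y$. Each nonzero $s$ in this space satisfies $\lambda_{s,v}\geq\gamma M\lambda_{Y,v}+O(1)$.
\end{lemma}

\begin{proof}
The $\mathbb{Q}$-divisor $\pi^*A-\gamma E$ is ample, and $\pi_*\OO_{\tilde X}(-jE)=\II_Y^j$ for large $j$. So the space is that of the sections of the very ample divisor $M(\pi^*A-\gamma E)$, and it has no common zero outside $Y$. The inequality follows from the monotonicity of local heights.
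\end{proof}

The infimum in \eqref{sigmadef} is at most $(A^n)^{1/n}$, and only finitely many numbers $e^{1/d}$, with $e\geq1$ and $1\leq d\leq n$ integers, lie below this bound. Hence the supremum is attained. We write $\sigma=\sigma(A)$ and fix an open set $X^\circ$ attaining it. After intersecting its conjugates, we may assume that $X^\circ$ is defined over $k$.

We next recall the parametric subspace theorem. Let $F$ be a $K$-vector space of dimension $N\geq2$ with a reference basis. For $v\in S$, let $s_{v,1},\ldots,s_{v,N}$ be a basis of $F$ and let $t_{v,1},\ldots,t_{v,N}$ be real numbers. For $v\notin S$, use the reference basis and $t_{v,j}=0$. Let $a_{v,j}$ be the corresponding coordinate forms. The \emph{twisted height} of a vector $f$ defined over a finite extension $K'$ of $K$ is
\[
\mathcal{H}_B(f)=\prod_v\prod_{w\mid v}\Big(\max_j\|a_{v,j}(f)\|_w\,B^{-t_{v,j}[K'_w:K_v]}\Big)^{1/[K':K]}.
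\]
For a subspace $W\subset F\otimes\bar K$, put $\omega(W)=\sum_{v\in S}\min_I\sum_{j\in I}t_{v,j}$, where $I$ runs over the sets for which $(a_{v,j})_{j\in I}$ restricts to a basis of the dual of $W$. The upper boundary of the convex hull of the points $(\dim W,\omega(W))$ is the Harder--Narasimhan polygon. Let $\mu_i$ be its slope over $[i-1,i]$. Then $\mu_1\geq\cdots\geq\mu_N$ and $\sum_i\mu_i=\sum_{v,j}t_{v,j}$.

\begin{theorem}[Faltings--W\"ustholz, Evertse--Ferretti]\label{param}
Each vertex of the polygon comes from exactly one subspace, and these subspaces form a flag. Given $\epsilon>0$, for all sufficiently large $B$, each nonzero member $W$ of the flag is spanned by vectors $f$ with $\mathcal{H}_B(f)\leq B^{-\mu_{\dim W}+\epsilon}$.
\end{theorem}

This is \cite[Section 15 and Theorem 16.1]{EF13}; see also \cite{FW}. The normalizations in \cite{EF13} are reached by shifting and rescaling the $t_{v,j}$ and by taking the $[K:\mathbb{Q}]$-th root of the height.

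Finally, we recall the local estimate of the determinant method \cite{HB,Sal}. Fix $m\geq1$. Let $C\subset\mathbb{P}^r(K)$ be a finite set that imposes independent conditions on forms of degree $m$, and let $\pp$ be a prime of $K$. Scale the coordinates of each point of $C$ to have maximum norm $1$ at $\pp$. Form the matrix of values at these points of all monomials of degree $m$, and put
\[
g_\pp(C)=-\log\max\|\text{minors of order }\#C\|_\pp\geq0,\qquad g_\pp(\emptyset)=0.
\]
By Laplace expansion,
\begin{equation}\label{superadd}
g_\pp(C\sqcup C')\geq g_\pp(C)+g_\pp(C').
\end{equation}
Let $\phi_d(a)$ be the least possible sum of the degrees of $a$ distinct monomials in $d$ variables.

\begin{lemma}\label{local}
Suppose that all points of $C$ have the same reduction modulo $\pp$. Suppose also that $r-d$ forms with $\pp$-integral coefficients vanish on $C$, and that their Jacobian matrix has rank $r-d$ at this reduction. Then $g_\pp(C)\geq\phi_d(\#C)\log N\pp$.
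\end{lemma}

\begin{proof}
Dehomogenize by a coordinate that is a unit at $\pp$. By the implicit function theorem over the completed local ring $\OO_\pp$, the affine coordinates of the points of $C$ are values of fixed power series in $\OO_\pp[[z_1,\ldots,z_d]]$ at points of $(\pp\OO_\pp)^d$. The same holds for monomials in the coordinates. Expand a minor multilinearly in these series. Terms in which a monomial in $z$ is repeated vanish, and the others have order at least $\phi_d(\#C)$.
\end{proof}

\section{A counting theorem for bases}\label{bases}

Fix $0<\eta<1$. For a positive integer $M$ with $L=MA$ very ample, embed $X$ in $\mathbb{P}^r$ by $|L|$, let $R$ be the homogeneous coordinate ring of $X_{\kbar}$, and put
\[
\tau=(1-\eta)\sigma M.
\]
We take $h_L$ to be the standard height in this embedding. For an integer $m\geq1$, a homogeneous ideal $J\subset R$, and a subvariety $V\subset X_{\kbar}$ with ideal $I(V)$, set
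\[
\rho_l(J,V)=\dim J_l/(J\cap I(V))_l,\qquad\theta(J,V)=\sum_{l=0}^{m-1}\rho_l(J,V).
\]
These numbers are additive: for a subvariety $V'\subset V$,
\begin{equation}\label{additive}
\rho_l(J,V)=\rho_l(J,V')+\rho_l(J\cap I(V'),V).
\end{equation}
Multiplication by a linear form not vanishing on $V$ shows that $\rho_l(J,V)$ is nondecreasing in $l$. In particular, $\rho_m(J,V)=0$ implies $\theta(J,V)=0$.

The first step bounds the exponent in Lemma \ref{local} from below by the additive quantity $\theta$. We use valuations as in \cite{KK}, the lattice form of the Brunn--Minkowski inequality as in \cite{GT}, and a lower bound for Hilbert functions as in \cite{Som}.

\begin{lemma}\label{growth}
For sufficiently divisible $M$, we have
\[
\phi_d(\rho_m(J,V))\geq d\,\tau\,\theta(J,V)
\]
for all $m$, all $J$, and all subvarieties $V$ of dimension $d\geq1$ that meet $X^\circ$.
\end{lemma}

\begin{proof}
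Fix $M_1$ with $M_1A$ very ample, and write $M=M_1(b+n)$ with $b$ large. In the embedding by $|M_1A|$, the degree of $V$ is at least $e=\lceil(\sigma M_1)^d\rceil$, and $e\leq e_0=\lceil(\sigma M_1)^n\rceil$. General linear forms $x_0,\ldots,x_d$ define a finite map $V\to\mathbb{P}^d$ of degree $\deg V$. For a further general linear form $y$, the ratio $y/x_0$ generates the extension of function fields. So the monomials $y^jx^\alpha$ of degree $b$ with $j<e$ are linearly independent on $V$. The Hilbert function $\chi$ of $V$ therefore satisfies
\[
(d!\,\chi(b))^{1/d}\geq\sigma M_1(b-e_0)\geq\tau,
\]
once $b$ exceeds a bound independent of $V$. We also take $b$ so large that $\tau\geq n+1$.

Choose a nonsingular point of $V$, and new linear forms $x_0,\ldots,x_d$ such that $x_0$ does not vanish there and the $z_i=x_i/x_0$ are local parameters. Regard sections as functions on $V$ by dividing by powers of $x_0$. Assign to each nonzero function the lexicographically least exponent in its Taylor series. A vector space of dimension $a$ gives exactly $a$ exponents, and exponents add under multiplication.

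Let $\Gamma_l$ be the set of exponents of $J_l|_V$, and $\Gamma$ that of the forms of degree $b$. Writing $\rho_l=\rho_l(J,V)$, we have $\#\Gamma_l=\rho_l$ and $\#\Gamma=\chi(b)$. Since $R_1$ contains all forms of degree $b+n$ in the sections of $M_1A$,
\[
\Gamma_{l+1}\supset\Gamma_l+\Gamma+\{0,1\}^d.
\]
With $Q=[0,1)^d$, this gives $\Gamma_{l+1}+Q\supset(\Gamma_l+Q)+(\Gamma+Q)$. By the Brunn--Minkowski inequality,
\[
(d!\,\rho_{l+1})^{1/d}\geq(d!\,\rho_l)^{1/d}+\tau\qquad\text{whenever }\rho_l>0.
\]

Put $\xi=(d!\,\rho_m)^{1/d}$ and $x_+=\max\{x,0\}$. Then $d!\,\rho_{m-j}\leq(\xi-j\tau)_+^d$ for $1\leq j\leq m$. The function $(\xi-x)_+^d$ is convex, so its value at $j\tau$ is at most its mean over the interval of length $\tau$ centered there. Hence
\begin{equation}\label{thetabound}
\tau\,\theta(J,V)\leq\frac1{d!}\int_{\tau/2}^\infty(\xi-x)_+^d\,dx\leq\frac{\rho_m\,(\xi-\tau/2)_+}{d+1}.
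\end{equation}

On the other hand, consider the translates of $Q$ by the exponents of $\rho_m$ distinct monomials. The integral of $x_1+\cdots+x_d$ over their union is the sum of the degrees plus $d\rho_m/2$. Among subsets of the positive orthant of volume $\rho_m$, this integral is least for the simplex $x_1+\cdots+x_d\leq\xi$. Thus
\[
\phi_d(\rho_m)\geq\frac{d\,\rho_m}{d+1}\Big(\xi-\frac{d+1}2\Big)_+.
\]
As $\tau\geq d+1$, the lemma follows from \eqref{thetabound}.
\end{proof}

For the rest of this section, fix such an $M$ and fix $m\geq1$. We say that a finite set $C\subset V$ \emph{interpolates} $(J,V)$ if evaluation at chosen coordinates of its points gives an isomorphism $J_m/(J\cap I(V))_m\to\kbar^{\,C}$. The next proposition extracts an interpolating set with highly divisible minors from any large set of points.

\begin{proposition}\label{cluster}
Let $K$ be a finite extension of $k$, let $S$ be a finite set of its places, and let $\epsilon>0$. The following holds for all sufficiently large $B$. For every nonempty set $\PP\subset X^\circ(K)$ of points with $H_L\leq B$, and every homogeneous ideal $J\subset R$, there are a subvariety $V\subset X_{\kbar}$ meeting $\PP$ and a set $C\subset\PP\cap V$ interpolating $(J,V)$, such that
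\[
\sum_{\pp\notin S}g_\pp(C)\geq\tau\,\theta(J,V)\,(\log\#\PP-\epsilon\log B).
\]
\end{proposition}

\begin{proof}
All constants below are independent of $B$, $\PP$, and $J$. Give each point of height at most $B$ coordinates in $\OO_K$ whose conjugates are $O(B)$ and which generate an ideal of bounded norm.

\emph{Step 1: spread sets.} Put $\Delta_n=\max\{m,\deg X\}$ and $\Delta_{d-1}=r\Delta_d^2$. Let $V\subset X_{\kbar}$ be a subvariety of dimension $d$ and degree at most $\Delta_d$. Call a nonempty finite set $\PP\subset V$ \emph{spread on $V$} if every form of degree at most $r\Delta_d$ that does not vanish on $V$ vanishes on at most a third of $\PP$.

If $\PP$ is not spread on $V$, then $d\geq1$. By B\'ezout's theorem, at least $\#\PP/(3\Delta_{d-1})$ of its points then lie on one subvariety of $V$ of dimension $d-1$ and degree at most $\Delta_{d-1}$. Repeating this, we see that every nonempty finite $\PP\subset V$ has a subset of size $\gg\#\PP$ that is spread on a subvariety of $V$.

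Suppose that $\PP$ is spread on $V$ and consists of $K$-points of height at most $B$. A form of degree $\Delta_d$ vanishes on $V$ if and only if it vanishes on $\PP$. By Cramer's rule, the space of these forms has a basis with coefficients in $\OO_K$ whose conjugates are at most $B^{O(1)}$. The Jacobian matrix of this basis has rank $r-d$ at a general point of $V$. Indeed, in general coordinates, the minimal equations of $x_{d+1},\ldots,x_r$ over $\kbar[x_0,\ldots,x_d]$ have degree at most $\deg V$ and are separable, and we can raise their degrees by multiplying by powers of $x_0$.

Select $r-d$ members $F_1,\ldots,F_{r-d}$ of the basis, and a maximal minor $G$ of their Jacobian matrix, such that $G$ does not vanish on $V$. Then $\deg G\leq r\Delta_d$. For $P\in\PP$, the number $G(P)$ is an algebraic integer whose norm is at most $B^{O(1)}$ in absolute value.

\emph{Step 2: auxiliary primes.} Put $u=\epsilon/(2n^2)$. There is a constant integer $\kappa$ such that any nonzero value $G(P)$ as above is divisible by fewer than $\kappa$ primes of norm at least $B^u$. Enlarging $\kappa$, we may also assume that two distinct points of height at most $B$ are congruent modulo fewer than $\kappa$ such primes. For large $B$, choose disjoint sets $\Pi_1,\ldots,\Pi_\kappa$, each consisting of $\kappa$ primes with norms in $[B^u,2B^u]$. These primes are outside $S$, and the chosen coordinates of every point have maximum norm $1$ at each of them.

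Say that a set has \emph{depth} $i$ if, for each $1\leq j\leq i$, there is a prime in $\Pi_j$ modulo which all its points are congruent. Put $g^{(i)}=\sum_{j>i}\sum_{\pp\in\Pi_j}g_\pp$.

\emph{Step 3: the induction.} We claim that there is a constant $c_0\geq0$ with the following property. Let $\PP\subset X^\circ(K)$ be a set of points of height at most $B$ which has depth $i$ and is spread on a subvariety $V$ of dimension $d$. Then, for every $J$, some $C\subset\PP$ interpolates $(J,V)$ and satisfies
\begin{equation}\label{claim}
g^{(i)}(C)\geq\tau\,\theta(J,V)\,\ell,\qquad\ell=\log\#\PP-dn\log(2B^u)-(\kappa-i)c_0.
\end{equation}

We use downward induction on $i$. If $d=0$, then $\PP$ is a single point and $\ell\leq0$, and we take $C=\PP$ or $C=\emptyset$. This covers the case $i=\kappa$, because a set of depth $\kappa$ is a single point, which cannot be spread on a variety of positive dimension.

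Let $d\geq1$. Put $J^0=J$, and suppose that $J^{a-1}$ has been defined and that $\rho_m(J^{a-1},V)>0$. Choose $f\in J^{a-1}_m$ not vanishing on $V$. At least a third of the points of $\PP$ satisfy $f(P)G(P)\neq0$. For each of them, some prime of $\Pi_{i+1}$ does not divide $G(P)$. So a single prime $\pp_a\in\Pi_{i+1}$ serves for at least $\#\PP/(3\kappa)$ of them.

The reductions of these points modulo $\pp_a$ lie in the locus $F_1=\cdots=F_{r-d}=0$, $G\neq0$. This locus has dimension $d$ and its closure has bounded degree, so it has $O((N\pp_a)^d)$ points over the residue field. Take the most frequent reduction and apply Step 1. We obtain a set $\PP_a\subset\PP$ of depth $i+1$, spread on a subvariety $V_a\subset V$, on which $f$ has no zero, and with
\begin{equation}\label{size}
\log\#\PP_a\geq\log\#\PP-d\log N\pp_a-c_0.
\end{equation}
This inequality fixes the choice of $c_0$.

Let $C_a\subset\PP_a$ be given by the induction hypothesis for $(J^{a-1},V_a)$, and write $\theta_a=\theta(J^{a-1},V_a)$. Then
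\begin{equation}\label{child}
g^{(i)}(C_a)\geq\tau\,\theta_a\,\ell.
\end{equation}
To see this, suppose first that $V_a=V$. Then $\#C_a=\rho_m(J^{a-1},V)$, and Lemmas \ref{local} and \ref{growth} give $g_{\pp_a}(C_a)\geq\tau\theta_a\,d\log N\pp_a$. Adding this to the bound for $g^{(i+1)}(C_a)$ and using \eqref{size} gives \eqref{child}. If instead $\dim V_a\leq d-1$, then \eqref{child} follows from the bound for $g^{(i+1)}(C_a)$ and \eqref{size} alone, since $d\log N\pp_a\leq n\log(2B^u)$.

Now put $J^a=J^{a-1}\cap I(V_a)$. As $f\notin I(V_a)$, equation \eqref{additive} shows that $\rho_m(J^a,V)<\rho_m(J^{a-1},V)$. The process therefore stops at some $b$ with $\rho_m(J^b,V)=0$, and then $\sum_a\theta_a=\theta(J,V)$ by \eqref{additive}. With respect to the filtration by the $J^a_m$, the matrix of evaluation on $C_1,\ldots,C_b$ is block triangular with invertible diagonal blocks. So the $C_a$ are disjoint, and their union $C$ interpolates $(J,V)$. Summing \eqref{child} and using \eqref{superadd} proves \eqref{claim}.

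To finish, replace the given set by a spread subset as in Step 1, and apply \eqref{claim} with $i=0$. The total loss is at most $n^2\log(2B^u)+O(1)$, which is less than $\epsilon\log B$ for large $B$.
\end{proof}

We now bring in the approximation conditions. Put
\[
N=\dim R_m,\qquad\Theta=\theta(R,X)=\sum_{l=0}^{m-1}\dim R_l.
\]

\begin{theorem}\label{basisthm}
Let $\BB$ be a nonempty finite set of bases of $R_m$ defined over $k$. There is a proper Zariski-closed subset $Z\subset X$ such that, for every finite extension $K$ of $k$ and every finite set $S$ of places of $K$,
\[
\sum_{P\in X(K)\setminus Z}\exp\frac{\Lambda(P)-(mN+1)h_L(P)}{\tau\Theta}<\infty,
\]
where
\[
\Lambda(P)=\sum_{v\in S}\max_{(s_j)\in\BB}\sum_{j=1}^N\lambda_{s_j,v}(P).
\]
\end{theorem}

\begin{proof}
Choose $\epsilon>0$ with $(2N+2\tau\Theta)\epsilon\leq1/3$, and put $T_0=mN\#\BB+1$. By a \emph{system} we mean a choice of $K$ and $S$, of bases $(s_{v,j})_j\in\BB$ for $v\in S$, and of numbers $t_{v,j}\geq0$ with $T=\sum_{v,j}t_{v,j}\leq T_0$. Its solutions at level $B$ form the set
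\[
\PP(B)=\{P\in X^\circ(K)\mid H_L(P)\leq B,\ \lambda_{s_{v,j},v}(P)\geq t_{v,j}\log B\text{ for all }v,j\}.
\]
Take a basis of $R_m$ consisting of monomials as the reference basis. Theorem \ref{param} attaches to each system a flag in $R_m$ and slopes $\mu_i$ with sum $T$. They lie in $[0,T_0]$, because $0\leq\omega(W)\leq T$ for every $W$.

Only finitely many flags occur. Indeed, $\dim W$ and $\omega(W)$ are determined by the list of those sets of coordinate forms of bases in $\BB$ that are independent on $W$. A member of the flag is thus the only subspace with its list, and there are finitely many lists. For each flag, fix a basis $e_1,\ldots,e_N$ of $R_m$ such that each member of the flag is spanned by an initial segment. Let $\mu_i'$ be $\mu_i$ rounded down to a multiple of $\epsilon$. Sorting the systems by their flag and by $(\mu_i')$ divides them into finitely many \emph{classes}.

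\emph{Step 1: an upper bound for divisibility.} Fix a system and let $B$ be large. We claim that if $C\subset\PP(B)$ and $I\subset\{1,\ldots,N\}$ have the same size, and $\det(e_i(P))_{i\in I,P\in C}\neq0$, then
\begin{equation}\label{upper}
\sum_{\pp\notin S}g_\pp(C)\leq\sum_{i\in I}(m-\mu_i'+\epsilon)\log B.
\end{equation}
We may assume that $C$ is nonempty. Theorem \ref{param} gives a basis $f_1,\ldots,f_N$, adapted to the same flag, with $\mathcal{H}_B(f_j)\leq B^{-\mu_j+\epsilon/2}$. Each $e_i$ is a combination of the $f_j$ with $\mu_j\geq\mu_i$. By multilinearity, there is a set $I'$ with
\[
D=\det(f_j(P))_{j\in I',P\in C}\neq0,\qquad\sum_{j\in I'}\mu_j\geq\sum_{i\in I}\mu_i.
\]
We estimate $D$ at all places of a number field over which the $f_j$ are defined. At places above $S$, expand $f_j$ in the basis $(s_{v,i})_i$ and use the inequalities defining $\PP(B)$. At the other archimedean places, expand $f_j$ in monomials. At places above a prime $\pp\notin S$, expand $f_j$ in monomials and apply the Cauchy--Binet formula, which bounds $D$ in terms of the minors defining $g_\pp(C)$. The product formula yields
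\[
0\leq\sum_{j\in I'}\log\mathcal{H}_B(f_j)+m\sum_{P\in C}h_L(P)-\sum_{\pp\notin S}g_\pp(C)+O(1),
\]
with $O(1)$ depending only on the system. This implies \eqref{upper}.

\emph{Step 2: counting the solutions.} Fix a class, and put
\begin{equation}\label{delta}
\delta=\frac{mN-\sum_i\mu_i'+N\epsilon}{\tau\Theta}+2\epsilon.
\end{equation}
We claim that there is a nonzero $f\in R_m$ such that every system in the class satisfies
\begin{equation}\label{few}
\#\{P\in\PP(B)\mid f(P)\neq0\}\leq B^\delta
\end{equation}
for all sufficiently large $B$, the threshold depending on the system. The number $\delta$ may be negative, in which case the set is empty.

Suppose that there is no such $f$. Put $J^0=R$. As long as $J^{a-1}_m\neq0$, choose a nonzero $f\in J^{a-1}_m$. Some system in the class violates \eqref{few} for arbitrarily large $B$. Take such a $B$, large enough for Step 1 and Proposition \ref{cluster}, and apply the proposition to the set in \eqref{few} and the ideal $J^{a-1}$. We obtain a subvariety $V_a$ on which $f$ does not vanish, and a set $C_a$ interpolating $(J^{a-1},V_a)$. Combining the proposition with \eqref{upper} and dividing by $\log B$, we find that
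\begin{equation}\label{each}
\tau\,\theta(J^{a-1},V_a)(\delta-\epsilon)\leq\sum_{i\in I}(m-\mu_i'+\epsilon)
\end{equation}
whenever $\det(e_i(P))_{i\in I,P\in C_a}\neq0$. This inequality no longer involves $B$ or the particular system. Put $J^a=J^{a-1}\cap I(V_a)$.

The dimension of $J^a_m$ decreases strictly, so $J^b_m=0$ for some $b$. By \eqref{additive}, we have $\sum_a\theta(J^{a-1},V_a)=\Theta$. As before, block triangularity shows that the $C_a$ are disjoint, that they contain $N$ points in all, and that the $N\times N$ matrix $(e_i(P))$ formed with these points is invertible. By Laplace expansion, $\{1,\ldots,N\}$ has a partition into sets $I_a$ with $\det(e_i(P))_{i\in I_a,P\in C_a}\neq0$ for every $a$. Summing \eqref{each} gives
\[
\tau\Theta(\delta-\epsilon)\leq mN-\sum_i\mu_i'+N\epsilon,
\]
which contradicts \eqref{delta}. This proves the claim. Since $\sum_i\mu_i'\geq T-N\epsilon$, every system in the class satisfies
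\begin{equation}\label{deltabound}
\tau\Theta\,\delta\leq mN-T+\tfrac13.
\end{equation}

\emph{Step 3: summation.} Let $Z$ be the union of $X\setminus X^\circ$, the zero sets of the members of the bases in $\BB$, and the zero sets of the forms $f$ from Step 2, one for each class, together with their conjugates. This set does not depend on $K$ or $S$.

Fix $K$ and $S$. We may assume that $S$ is nonempty. Let $B$ be a large power of $2$, and let $P\in X(K)\setminus Z$ satisfy $B/2<H_L(P)\leq B$. Choose bases attaining the maxima in $\Lambda(P)$, and let $t_{v,j}$ be $\lambda_{s_{v,j},v}(P)/\log B$ rounded down to a multiple of $1/(3N\#S)$. Then
\[
T\log B\leq\Lambda(P)\leq(T+\tfrac13)\log B.
\]
Each section $s$ occurring in $\BB$ satisfies $\sum_{v\in S}\lambda_{s,v}\leq mh_L+O(1)$, so $T\leq T_0$ for large $B$. Thus $P$ is a solution at level $B$ of one of finitely many systems, which do not depend on $B$. By \eqref{few} and \eqref{deltabound}, the points assigned to one system contribute
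\[
\ll B^\delta B^{(T+1/3-mN-1)/(\tau\Theta)}\leq B^{-1/(3\tau\Theta)}
\]
to the series. These bounds have a finite sum over the powers of $2$. The remaining points have bounded height, so there are finitely many of them.
\end{proof}

\section{Proofs of Theorems \ref{mthm}, \ref{wthm}, \ref{betathm} and Corollary \ref{manin}}\label{proofs}

We now construct bases to which Theorem \ref{basisthm} applies. The replacement of subschemes by linearly equivalent divisors is due to Heier and Levin \cite{HL}. The treatment of weights follows \cite{HL2} and Quang's use of generic linear combinations \cite{Quang}. The estimate \eqref{basisbound} plays the role of the Hilbert weight estimate in \cite{EF08}.

\begin{proof}[Proof of Theorem \ref{wthm}]
Choose $0<\eta<1$ such that $c_1=(n+1+\eta)/(1-\eta)^2$ is at most $n+1+\epsilon$. Choose rational numbers $\gamma_i$ with $(1-\eta)\epsilon_{Y_i}(A)\leq\gamma_i<\epsilon_{Y_i}(A)$. Fix $M$ for which Lemma \ref{growth} holds and Lemma \ref{sections} holds for all the spaces
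\[
W_i=H^0(X,\OO(L)\otimes\II_{Y_i}^{\gamma_iM}).
\]

We make the following construction for each ordering of the subschemes, and describe it for $Y_1,\ldots,Y_q$. Let $b_0=0$ and $b_j=\codim(Y_1\cap\cdots\cap Y_j)$. Successively choose general sections $y_1,\ldots,y_{n+1}$ of $L$ over $k$, with $y_l\in W_1+\cdots+W_j$ when $b_{j-1}<l\leq b_j$, and with no condition when $l>b_q$. The base locus of the space from which $y_l$ is taken has codimension at least $l$. By induction, the set $y_1=\cdots=y_l=0$ has codimension $l$. In particular, $y_1,\ldots,y_{n+1}$ have no common zero.

Let $v\in S$, and suppose that $P$ is a point for which the numbers $a_j=\gamma_j\lambda_{Y_j,v}(P)$ are nonincreasing. Put $a_{q+1}=0$. For $l\leq b_j$, Lemma \ref{sections} gives $\lambda_{y_l,v}(P)\geq Ma_j+O(1)$. Hence
\[
\sum_l\lambda_{y_l,v}(P)\geq M\sum_{j=1}^q(b_j-b_{j-1})a_j+O(1)=M\sum_{j=1}^qb_j(a_j-a_{j+1})+O(1).
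\]
If $Y_1\cap\cdots\cap Y_j$ is nonempty, then $b_j\geq c_{1,v}+\cdots+c_{j,v}$ by \eqref{weights}. If it is empty, then $a_j=O(1)$. Therefore
\begin{equation}\label{ybound}
\sum_l\lambda_{y_l,v}(P)\geq(1-\eta)M\sum_{j=1}^qc_{j,v}\,\epsilon_{Y_j}(A)\lambda_{Y_j,v}(P)+O(1).
\end{equation}

The $y_l$ define a finite morphism $X\to\mathbb{P}^n$ of degree $L^n$. So $R$ is a finite module of rank $L^n$ over $\kbar[y_1,\ldots,y_{n+1}]$. Choose $L^n$ elements of $R$ that are independent over this ring, defined over $k$, and homogeneous of a common degree $m_0$. For $m\geq m_0$, their products with the monomials of degree $m-m_0$ in the $y_l$ are linearly independent. Extend these products to a basis $s_1,\ldots,s_N$ of $R_m$ over $k$. Then
\begin{equation}\label{basisbound}
\sum_{j=1}^N\lambda_{s_j,v}\geq L^n\binom{m-m_0+n}{n+1}\sum_l\lambda_{y_l,v}+O(1).
\end{equation}
As $m\to\infty$, the coefficient in \eqref{basisbound}, the number $\Theta$, and the number $mN/(n+1)$ are all asymptotic to $L^nm^{n+1}/(n+1)!$. Fix $m$ so large that the coefficient is at least $(1-\eta)\Theta$ for every ordering, and that $mN+1\leq(n+1+\eta)\Theta$.

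Let $\BB$ consist of the bases so obtained, one for each ordering. It does not depend on $K$, $S$, or the weights. By \eqref{ybound} and \eqref{basisbound},
\begin{equation}\label{compare}
\Lambda\geq(1-\eta)^2M\Theta\,\Psi+O(1),\qquad mN+1\leq(n+1+\eta)\Theta.
\end{equation}
Let $Z$ be the union of the set given by Theorem \ref{basisthm} and the supports of the $Y_i$. Since $\tau=(1-\eta)\sigma M$ and $h_L=Mh_A+O(1)$, we obtain
\[
\sum_{P\in X(K)\setminus Z}\exp\Big(\frac{1-\eta}{\sigma}\big(\Psi(P)-c_1h_A(P)\big)\Big)<\infty.
\]
The terms of this series are bounded, so it still converges when they are raised to the power $1/(1-\eta)$. As $c_1\leq n+1+\epsilon$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm}]
Apply Theorem \ref{wthm} to the list of all the $Y_{i,v}$. At the place $v$, give weight $1$ to $Y_{0,v},\ldots,Y_{n,v}$ and weight $0$ to the other entries. Condition \eqref{weights} holds by general position.
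\end{proof}

\begin{proof}[Proof of Corollary \ref{manin}]
We use induction on $n$, the case of a point being trivial. We may assume that $U$ is nonempty, so that $\sigma(A)\geq s$. Theorem \ref{wthm} with all weights zero gives the bound outside a proper closed subset $Z$. The irreducible components of the closure of $U(k)\cap Z$ are varieties over $k$ of smaller dimension. They satisfy the hypothesis with the same $s$, so the induction hypothesis applies to them. For the last assertion, take $U=X$ and $s=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{betathm}]
Take $\eta$ as in the proof of Theorem \ref{wthm} and $M$ as in Lemma \ref{growth}. It suffices to find $m$ and $\BB$ satisfying \eqref{compare}. We use the bases of Ru and Vojta \cite[Section 6]{RV}. Write $\beta_i=\beta_{A,D_i}$, which is positive because $A$ is ample. Take $m$ so large that $R_m=H^0(X_{\kbar},mL)$, that $(1-\eta)(n+1)\Theta\leq mN\leq(n+1+\eta)\Theta-1$, and that
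\[
\sum_{l\geq1}h^0(X,mL-lD_i)\geq(1-\eta/2)\beta_i\,mMN\qquad\text{for all }i.
\]

Let $I$ be a nonempty set of indices with $\bigcap_{i\in I}D_i\neq\emptyset$, and let $\mathbf{t}\in\mathbb{R}_{\geq0}^I$ be nonzero. Autissier's concavity theorem \cite[Th\'eor\`eme 3.6]{Aut} gives a basis $s_1,\ldots,s_N$ of $H^0(X,mL)$ and numbers $\nu_j\geq0$ with the following two properties. First, $s_j$ lies locally in the sum of the ideals $\OO(-\sum_{i\in I}b_iD_i)$ with $\mathbf{b}\in\mathbb{Z}_{\geq0}^I$ and $\mathbf{t}\cdot\mathbf{b}\geq\nu_j$. Second,
\[
\sum_j\nu_j\geq\sum_{i\in I}t_i\sum_{l\geq1}h^0(X,mL-lD_i).
\]
Choose $\xi>0$ with $\xi\sum_i\beta_i\leq(\eta/2)\min_i\beta_i$. Let $\BB$ contain one such basis for each $I$ and each nonzero $\mathbf{t}\in(\xi\mathbb{Z}\cap[0,1])^I$.

Given $P$ and $v$, there is a set $I$ as above such that $\lambda_{D_i,v}(P)=O(1)$ for $i\notin I$. Put $x=\sum_{i\in I}\lambda_{D_i,v}(P)$, which we may assume to be positive. Let $t_i$ be $\lambda_{D_i,v}(P)/x$ rounded down to a multiple of $\xi$. By the choice of $\xi$,
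\[
x\sum_{i\in I}\beta_it_i\geq(1-\eta/2)\sum_{i\in I}\beta_i\lambda_{D_i,v}(P).
\]
The first property of the corresponding basis gives $\lambda_{s_j,v}(P)\geq\nu_jx+O(1)$. By the second,
\[
\sum_j\lambda_{s_j,v}(P)\geq(1-\eta)\,mMN\sum_{i=1}^q\beta_i\lambda_{D_i,v}(P)+O(1).
\]
Summing over $v\in S$ gives \eqref{compare}.
\end{proof}

\section{Comparing the bounds with examples}\label{examples}

The first example shows that Corollary \ref{count} is sharp throughout its range.

\begin{example}\label{exPn}
Let $k=\mathbb{Q}$, $X=\mathbb{P}^n$, and $S=\{\infty,2\}$, and let $A$ be a hyperplane. At both places, take the coordinate hyperplanes with their standard local heights. Then $\sigma(A)$ and all the Seshadri constants equal $1$.

Fix $0\leq c<n+1$. For large $y$, let $a$ be the least integer with $(2^ay)^{n+1-c}\geq(2y)^{n+1}$. Consider the points $P=(x_0:2^ax_1:x_2:\cdots:x_n)$, where the $x_i\in[y,2y]$ are odd integers without a common factor. They satisfy
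\[
\Psi(P)=(n+1)h_A(P)-\sum_i\log x_i\geq c\,h_A(P),
\]
and their heights are at most $B=2^{a+1}y\asymp y^{(n+1)/(n+1-c)}$. There are $\gg y^{n+1}$ of them, and any fixed proper closed subset $Z$ contains only $O(y^n)$. So the set in Corollary \ref{count} has $\gg B^{n+1-c}$ elements, whatever $Z$ is. Replacing $A$ by a multiple gives a sharp example for every positive integer value of $\sigma(A)$.
\end{example}

The second example shows that the power $1/\sigma(A)$ can be optimal even on a variety with far fewer than $B^{(n+1)/\sigma(A)}$ points.

\begin{example}\label{excone}
Let $W\subset\mathbb{P}^r$ be a variety over $\mathbb{Q}$ of dimension $n-1\geq1$ with $W(\mathbb{Q})$ dense. Let $X\subset\mathbb{P}^{r+1}$ be the cone over $W$, with vertex $o$, and let $A$ be a hyperplane section. Since $X$ is covered by lines, $\sigma(A)=1$. Since linear forms generate the ideal of $o$, we have $\epsilon_o(A)\geq1$. Take $S=\{\infty\}$ and $Y_{0,\infty}=\cdots=Y_{n-1,\infty}=o$, and let $Y_{n,\infty}$ be a hyperplane section avoiding $o$. These subschemes are in general position.

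Given a proper closed subset $Z\subset X$, choose $w\in W(\mathbb{Q})$ whose line is not contained in $Z$. Write $w$ in coprime integer coordinates, and let $P=(w:z)$ with $z$ a large positive integer. Both $h_A(P)$ and $\lambda_{o,\infty}(P)$ equal $\log z+O(1)$, so $\Psi(P)\geq nh_A(P)+O(1)$. If the power $1/\sigma(A)$ in \eqref{series} is replaced by $s$, these points contribute $\gg\sum_zz^{-s(1+\epsilon)}$. For any $0<s<1$, this diverges once $\epsilon$ is small.

Now let $W$ be a power of an elliptic curve of positive rank. The line over $w$ contains $O(B^2/H(w))$ rational points of height at most $B$ other than $o$. The series $\sum_wH(w)^{-1}$ converges, by the Mordell--Weil theorem and the quadratic growth of the height. So the growth exponent of $X(\mathbb{Q})$ is $\alpha=2$, and the power $\alpha/(n+1)<1$ does not suffice in \eqref{series}.
\end{example}

\end{document}
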